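# The correlation constant of matroids lies between 4/3 and (3+2√2)/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brändén and Huh characterized matroids and M-convex sets as the sets whose generating polynomials are Lorentzian, or equivalently homogeneous and 2-Rayleigh. They conjectured that for matroids 2 can be replaced by 8/7. We replace 2 by $(3+2\sqrt2)/4<1.458$, and we disprove the conjecture by showing that no constant below $4/3$ works. When one of the two elements is free, the exact constant is $4/3$. We also improve the constant 2 for all M-convex functions, and we show that the correlation constant of a field depends on the field.

## 1. Introduction

A polynomial $f$ with nonnegative coefficients is *$C$-Rayleigh* if
$$\partial^\gamma f(w)\,\partial^{\gamma+e_i+e_j}f(w)\le C\,\partial^{\gamma+e_i}f(w)\,\partial^{\gamma+e_j}f(w)$$
for all $i,j$, all $\gamma\in\mathbb N^n$ and all $w\in\mathbb R^n_{\ge0}$. For a finite set $J\subseteq\mathbb N^n$ and an M-convex function $\nu$ on $\mathbb N^n$, put
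$$f_J=\sum_{\alpha\in J}\frac{w^\alpha}{\alpha!},\qquad f^\nu_t=\sum_{\alpha\in\operatorname{dom}\nu}t^{\nu(\alpha)}\frac{w^\alpha}{\alpha!}.$$

The *odds ratio* of distinct elements $i,j$ in a random set $A$ is
$$\frac{\Pr(i\in A,\ j\in A)\,\Pr(i\notin A,\ j\notin A)}{\Pr(i\in A,\ j\notin A)\,\Pr(i\notin A,\ j\in A)}.$$
If it is at most $C$, where $C\ge1$, then $\Pr(i,j\in A)\le C\Pr(i\in A)\Pr(j\in A)$.

Given positive weights $w_e$, choose a basis $B$ of a matroid with probability proportional to $w^B=\prod_{e\in B}w_e$. The *correlation constant* $\alpha_{\rm Mat}$ is the supremum of the odds ratio over all matroids, weights and pairs for which the denominator is nonzero. The constant $\alpha_{\mathbb F}$ is the same supremum over matroids representable over a field $\mathbb F$ [HSW]. If a basis polynomial is $C$-Rayleigh, its odds ratios are at most $C$, as one sees by setting $w_i=w_j=0$.

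### Previously known results

Brändén and Huh [BH, Theorem 3.10] proved that the following are equivalent for nonempty $J$:

* $J$ is M-convex;
* $f_J$ is Lorentzian;
* $f_J$ is homogeneous and 2-Rayleigh.

They also proved that $f^\nu_t$ is Lorentzian, hence 2-Rayleigh, for $0<t\le1$ [BH, Theorem 3.14]. In degree $d$ their constant is $2(1-1/d)$, and this is optimal for general Lorentzian polynomials [BH, Propositions 2.19 and 2.24].

Huh, Schröter and Wang [HSW] (see also [S]) proved that
$$8/7\le\alpha_{\mathbb F}\le\alpha_{\rm Mat}\le2$$
for every field. They asked whether 2 can be lowered and whether $\alpha_{\mathbb F}$ depends on $\mathbb F$. As an improvement of their characterization, Brändén and Huh conjectured that every matroid basis polynomial is $8/7$-Rayleigh [BH, Conjecture 3.12]. I know of no later improvement of either bound.

### New results

Put
$$\kappa=\frac{3+2\sqrt2}{4}=1.4571\ldots,\qquad \rho_q=\frac{q(1+\sqrt2)}{2q-1+\sqrt2}.$$

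**Theorem A.**

1. A nonempty finite set $J\subseteq\mathbb N^n$ is M-convex if and only if $f_J$ is homogeneous and $\kappa$-Rayleigh.
2. If $\nu$ is M-convex and $0<t\le1$, then $f^\nu_t$ is $16/\pi^2$-Rayleigh. Here $16/\pi^2=1.6211\ldots$.
3. For every infinite field $\mathbb F$,
$$4/3\le\alpha_{\mathbb F}\le\alpha_{\rm Mat}\le\kappa .$$
The $8/7$ conjecture already fails for a matroid of rank 11 on 22 elements.

An element of a matroid is *free* if it is not a coloop and every circuit containing it is spanning. If both $i$ and $j$ are free, the odds ratio is less than 1 [HSW]. We determine the exact constant when only one of them is assumed free.

**Theorem B.** Suppose that $B-i+j$ is a basis whenever $B$ is a basis containing $i$ and not $j$. This holds, for example, if $j$ is free. Then the odds ratio of $i,j$ in a weighted random basis is at most $4/3$. The constant is best possible, even for free $j$.

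**Theorem C.** For every prime power $q$,
$$\frac{4q}{3q+1}\le\alpha_{\mathbb F_q}\le\rho_q^2 .$$
In particular,
$$\alpha_{\mathbb F_2}<1.197<\tfrac65\le\alpha_{\mathbb F_3}<1.276<\tfrac43\le\alpha_{\mathbb Q},$$
so the correlation constant depends on the field.

The method also applies to other measures for which [BH, §§4.3, 4.5] gives the constant 2.

**Theorem D.** Let $M$ be a matroid with positive weights.

1. All odds ratios are at most $\kappa$ for a weighted random independent set. The same holds for the random-cluster measure $\Pr(A)\propto t^{-\operatorname{rk}A}w^A$ with $0<t\le1$.
2. If $M$ is binary, all odds ratios of a weighted random independent set are at most $4/3$. In particular, a weighted random forest $F$ in any finite graph satisfies $\Pr(i,j\in F)\le\frac43\Pr(i\in F)\Pr(j\in F)$.

Kahn [K] and Grimmett–Winkler [GW] conjectured the constant 1 for forests. Correlations in forests and in the random-cluster model are also studied in the recent preprints [ÇR, TZ]. I have not compared Theorem D with the bounds there, and for Theorem D I claim only the improvement on [BH].

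### Method

The constant 2 is optimal for Lorentzian polynomials, so more than the Lorentzian property of $f_J$ is needed. We extend a matroid by points on the line through $i$ and $j$, do the same for its dual, and pair the two Lorentzian polynomials. This yields one inequality for each convex region in a family of planar regions (Theorem 3.1). We then choose the region well.

Pairing a basis polynomial with that of a dual matroid is an idea used in [AGV] to count common bases. A matroid and its dual are also used together in [ADH]. Chan and Pak [CP] use the number of points on a line to sharpen Mason's inequality, and Section 5 is in that spirit. The examples in Section 6 modify the Seymour–Winkler–Sudan and spike examples described in [HSW]: several lines through $i$ are replaced by two large subspaces.

## 2. Preliminaries

Write $|\alpha|$ for the sum of the coordinates of a vector $\alpha$.

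Call a finitely supported function $\mu:\mathbb Z^n\to\mathbb R_{\ge0}$ an *M-weight* if it has the following property. For $\alpha,\beta\in\operatorname{supp}\mu$ and any $k$ with $\alpha_k>\beta_k$, there is $l$ with $\alpha_l<\beta_l$ and
$$\mu(\alpha)\mu(\beta)\le\mu(\alpha-e_k+e_l)\,\mu(\beta+e_k-e_l).$$
This says that $-\log\mu$ is M-convex. The $\{0,1\}$-valued M-weights are the indicators of finite M-convex sets. The sum $|\alpha|$ is constant on the support of an M-weight. Functions defined on a subset of $\mathbb Z^n$ are extended by zero.

A *product weight* is a function $\omega(\alpha)=\prod_k\omega_k(\alpha_k)$, where each $\omega_k:\mathbb Z\to\mathbb R_{\ge0}$ is log-concave and its support is an interval. Examples are indicators of boxes, and the functions $w^\alpha$ and $w^\alpha/\alpha!$ on $\mathbb N^n$ for $w\ge0$, with $0^0=1$.

We use three standard facts from discrete convex analysis.

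**(M1)** M-weights are preserved by permuting coordinates, translating, the reflection $\alpha\mapsto-\alpha$, taking positive powers, and multiplying by a product weight. Each assertion follows directly from the definition.

**(M2)** M-weights are preserved by the following two operations [KMT, §§4–5]:

* *splitting* a coordinate: $\mu'(\alpha,b',b'')=\mu(\alpha,b'+b'')$, restricted to a finite box;
* *aggregating* two coordinates: $\mu'(\alpha,b)=\max_{b'+b''=b}\mu(\alpha,b',b'')$.

**(M3)** If $I$ is the set of integer points of an integral polymatroid, then $\{(\alpha,-|\alpha|):\alpha\in I\}$ is M-convex [Mu, Chapter 4]. This applies in particular to the independent sets of a matroid.

Let $N$ be the linear operator $x^\alpha\mapsto x^\alpha/\alpha!$. We use three results from [BH].

**(L1)** If $\mu$ is an M-weight supported in $\mathbb N^n$, then $N(\sum_\alpha\mu(\alpha)x^\alpha)$ is Lorentzian (Corollary 3.16).

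**(L2)** If $N(\Phi)$ and $N(\Psi)$ are Lorentzian, so is $N(\Phi\Psi)$ (Corollary 3.8).

**(L3)** Taking partial derivatives and setting variables to zero preserve the Lorentzian property. A Lorentzian quadratic form has at most one positive eigenvalue (Theorems 2.10 and 2.25).

The property of having at most one positive eigenvalue survives every real linear substitution.

**Lemma 2.1 (pairing).** Let $f$ and $g$ be M-weights on $\mathbb Z^E\times\mathbb N^S$ and $\mathbb Z^E\times\mathbb N^T$. Then
$$R(x,y)=\sum_{\alpha,\beta,\gamma}f(\alpha,\beta)\,g(-\alpha,\gamma)\,\frac{x^\beta}{\beta!}\,\frac{y^\gamma}{\gamma!}$$
is Lorentzian.

*Proof.* Choose $m\in\mathbb N^E$ so large that
$$\Phi=\sum f(\alpha,\beta)z^{\alpha+m}x^\beta\quad\text{and}\quad\Psi=\sum g(\alpha,\gamma)z^{\alpha+m}y^\gamma$$
are polynomials. By (L1) and (L2), $N(\Phi\Psi)$ is Lorentzian. Since $R=\partial_z^{2m}N(\Phi\Psi)|_{z=0}$, the claim follows from (L3). ∎

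## 3. The area inequality

A *corner* is a nonempty compact convex set $P\subseteq\mathbb R^2_{\ge0}$ such that $0\le z'\le z$ and $z\in P$ imply $z'\in P$. Its support function is
$$h_P(u,v)=\max\{u\xi+v\eta:(\xi,\eta)\in P\}.$$

In this section and the next, $\mu$ is an M-weight on $\mathbb Z^E\times\{0,1\}^2$ and $\omega$ is a product weight on $\mathbb Z^E$. Put
$$F_{ab}=\sum_\alpha\omega(\alpha)\,\mu(\alpha,a,b),\qquad u_\alpha=\sqrt{\mu(\alpha,1,0)},\qquad v_\alpha=\sqrt{\mu(\alpha,0,1)}.$$

**Theorem 3.1.** For every corner $P$,
$$2\operatorname{area}(P)\,\sqrt{F_{00}F_{11}}\ \le\ \sum_\alpha\omega(\alpha)\,h_P(u_\alpha,v_\alpha)^2 .$$

*Proof.* **Step 1: polygons.** Approximating from inside, we may assume that $P$ is a polygon of positive area. The part of its boundary off the axes is a path $z_0,\dots,z_n$ from the horizontal axis to the vertical axis. Write its nonzero steps as $z_k-z_{k-1}=(-p_k,r_k)$, with $p_k,r_k\ge0$. Then
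$$z_m=\Big(\sum_{k>m}p_k,\ \sum_{k\le m}r_k\Big),$$
and convexity gives $p_kr_l\le p_lr_k$ for $k\le l$.

Summing the areas of the trapezoids under the edges gives
$$2\operatorname{area}(P)=\sum_lp_lr_l+2\sum_{k<l}p_lr_k=\sum_{k,l}\max(p_kr_l,\,p_lr_k).\tag{1}$$
For $u,v\ge0$, the indices $k$ with $r_kv>p_ku$ form an initial segment. Hence
$$h_P(u,v)=\max_m\Big(\sum_{k\le m}r_kv+\sum_{k>m}p_ku\Big)=\sum_k\max(p_ku,\,r_kv).\tag{2}$$

**Step 2: one new coordinate for each edge.** For an M-weight $\sigma$ on $\mathbb Z^E\times\{0,1\}^2$, define a function on $\mathbb Z^E\times\mathbb N^n$ by
$$\widehat\sigma(\alpha,\beta)=\max\big\{\sigma(\alpha,|a|,|b|)\,p^ar^b:\ a,b\in\mathbb N^n,\ a+b=\beta\big\}.$$
It is obtained by splitting each of the last two coordinates into $n$ coordinates, multiplying by the product weight $p^ar^b$, and aggregating each $a_k$ with $b_k$. So it is an M-weight. It vanishes for $|\beta|>2$, and
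$$\begin{aligned}
\widehat\sigma(\alpha,0)&=\sigma(\alpha,0,0),\\
\widehat\sigma(\alpha,e_k)&=\max\big(p_k\,\sigma(\alpha,1,0),\ r_k\,\sigma(\alpha,0,1)\big),\\
\widehat\sigma(\alpha,e_k+e_l)&=\max(p_kr_l,\,p_lr_k)\,\sigma(\alpha,1,1).
\end{aligned}\tag{3}$$
The last formula includes the case $k=l$.

**Step 3: pairing with the dual.** By (M1), the functions
$$\sigma(\alpha,a,b)=\sqrt{\mu(\alpha,a,b)},\qquad \tau(\alpha,a,b)=\sqrt{\mu(-\alpha,\,1-b,\,1-a)}$$
are M-weights. They satisfy
$$\sigma(\alpha,1,0)=\tau(-\alpha,1,0)=u_\alpha,\qquad \sigma(\alpha,0,1)=\tau(-\alpha,0,1)=v_\alpha,$$
$$\sigma(\alpha,1,1)\,\tau(-\alpha,0,0)=\mu(\alpha,1,1),\qquad \sigma(\alpha,0,0)\,\tau(-\alpha,1,1)=\mu(\alpha,0,0).$$

Apply Lemma 2.1 to $f=\omega\widehat\sigma$ and $g=\widehat\tau$. Let $d$ be the coordinate sum on $\operatorname{supp}\mu$. A nonzero term of $R$ has $|\alpha|+|\beta|=d$ and $|\alpha|+2-|\gamma|=d$. Thus $|\beta|+|\gamma|=2$, and $R$ is a quadratic form.

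Set every $x_k=X$ and every $y_k=Y$. By (1), (2) and (3), $R$ becomes
$$\operatorname{area}(P)\,F_{11}X^2+\Big(\sum_\alpha\omega(\alpha)\,h_P(u_\alpha,v_\alpha)^2\Big)XY+\operatorname{area}(P)\,F_{00}Y^2 .$$
This form has nonnegative coefficients, and by (L3) it is not positive definite. Its discriminant is therefore nonnegative, which is the claim. ∎

## 4. Upper bounds

**Proposition 4.1.** The inequality $F_{00}F_{11}\le C\,F_{10}F_{01}$ holds with

1. $C=16/\pi^2$ in general;
2. $C=\kappa$ if $\mu$ is $\{0,1\}$-valued;
3. $C=4/3$ if $\mu$ is $\{0,1\}$-valued and $\mu(\alpha,1,0)\le\mu(\alpha,0,1)$ for all $\alpha$.

*Proof.* Fix $c,s>0$ with $c^2+s^2=1$. In each case we find a corner $P$ such that
$$h_P(u_\alpha,v_\alpha)^2=c^2u_\alpha^2+s^2v_\alpha^2\ \text{ for all }\alpha,\qquad \operatorname{area}(P)\ge cs/\sqrt C .$$
Theorem 3.1 then gives
$$\sqrt{F_{00}F_{11}}\le\sqrt C\cdot\frac{c^2F_{10}+s^2F_{01}}{2cs}.$$
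The infimum of the last fraction over $c,s$ is $\sqrt{F_{10}F_{01}}$, so this suffices.

(1) Take the quarter ellipse $\xi^2/c^2+\eta^2/s^2\le1$, $\xi,\eta\ge0$. Its support function on $\mathbb R^2_{\ge0}$ is $\sqrt{c^2u^2+s^2v^2}$, and its area is $\pi cs/4$.

(2) Take the pentagon $0\le\xi\le c$, $0\le\eta\le s$, $\xi+\eta\le1$. Its support function takes the values $c,s,1$ at $(1,0),(0,1),(1,1)$, as required. Its area is
$$cs-\tfrac12(c+s-1)^2=c+s-1=\frac{2cs}{c+s+1}\ge\frac{2cs}{1+\sqrt2}=\frac{cs}{\sqrt\kappa}.$$

(3) Now $(u_\alpha,v_\alpha)$ is never $(1,0)$. Take the trapezoid $\xi\ge0$, $0\le\eta\le s$, $\xi+\eta\le1$. Its support function takes the values $s,1$ at $(0,1),(1,1)$. Its area is $s(2-s)/2$, which is at least $\sqrt3\,cs/2$ because $\sqrt3\,c+s\le2$. ∎

**Proof of Theorem A(1) and A(2).** Let $\mu_0$ be the indicator of an M-convex set $J$, or the function $t^\nu$ on $\operatorname{dom}\nu$. In both cases $\mu_0$ is an M-weight. Put $f=\sum\mu_0(\alpha)w^\alpha/\alpha!$.

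Fix $\gamma\in\mathbb N^n$, indices $i,j$ (possibly equal), and $w\ge0$. For $\alpha\in\mathbb N^n$ and $a,b\in\{0,1\}$, define
$$\mu(\alpha,a,b)=\mu_0(\alpha+\gamma+ae_i+be_j),\qquad\omega(\alpha)=w^\alpha/\alpha!.$$
The function $\mu$ comes from $\mu_0$ by translation and splitting, so it is an M-weight. Moreover,
$$F_{ab}=\partial^{\gamma+ae_i+be_j}f(w).$$
Parts (2) and (1) of Proposition 4.1 give the two Rayleigh inequalities.

The converse in A(1) holds because every homogeneous $C$-Rayleigh polynomial has M-convex support [BH, Theorem 2.23]. ∎

It follows that $\alpha_{\rm Mat}\le\kappa$.

**Proof of the inequality in Theorem B.** Let $\mu$ be the indicator of the bases, with $i,j$ as the last two coordinates, and let $\omega(\alpha)=w^\alpha$. The odds ratio is $F_{00}F_{11}/(F_{10}F_{01})$, and Proposition 4.1(3) applies. ∎

**Proof of Theorem D(1).** For independent sets, apply Proposition 4.1(2) to the M-convex set in (M3), giving weight 1 to every value of the added coordinate.

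For the random-cluster measure, the case $t=1$ is a product measure, so let $t<1$. Let $E_0$ be the ground set and $K\ge|E_0|$ an integer. The function
$$S\mapsto|S|,\qquad S\cup\{*\}\mapsto\operatorname{rk}S+K\qquad(S\subseteq E_0)$$
is monotone and submodular. The integer points of its polymatroid are the pairs $(1_A,h)$ with
$$0\le h\le K-(|A|-\operatorname{rk}A).$$

Apply (M3) and Proposition 4.1(2) with the product weight $(w/t)^{A\setminus\{i,j\}}\,t^{K-h}$. As $K\to\infty$, the sum of $t^{K-h}$ over $h$ tends to $t^{|A|-\operatorname{rk}A}/(1-t)$. Hence $F_{ab}$ tends to
$$\frac{t^{a+b}}{1-t}\sum_A t^{-\operatorname{rk}A}w^{A\setminus\{i,j\}},$$
where the sum is over the sets $A$ with $1_A(i)=a$ and $1_A(j)=b$. The prefactors cancel in the odds ratio. ∎

## 5. Finite fields

Let $M$ be represented by vectors $v_e$ over $\mathbb F_q$, for $e\in E\sqcup\{i,j\}$. If $v_i,v_j$ are dependent, no independent set contains both, and there is nothing to prove. So let $L=\langle v_i,v_j\rangle$ be a plane, and let $\mathcal P$ be the set of its $q+1$ one-dimensional subspaces.

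For an independent set $A\subseteq E$, put $L_A=L\cap\operatorname{span}A$. Let $U$, $m_p$ and $O$ be the sums of $w^A$ over the independent sets $A\subseteq E$ with $L_A=0$, $L_A=p$ and $L_A=L$, respectively. The empty set shows that $U>0$. Put
$$H_i=\sum_{p\ne\langle v_i\rangle}m_p,\qquad H_j=\sum_{p\ne\langle v_j\rangle}m_p,\qquad H=\sqrt{H_iH_j}.$$

**Proposition 5.1.** We have $OU\le\rho_q^2H^2+\rho_qHU$.

*Proof.* For $x\in\mathbb R^{\mathcal P}$, write
$$\ell_p(x)=|x|-x_p,\qquad G(x)=|x|^2-\sum_px_p^2,$$
where $|x|=\sum_px_p$ as before.

**Step 1: two M-weights.** Extend $M|E$ by one nonzero vector from each $p\in\mathcal P$. Define $f(1_A,\alpha_0;\,1_S,\beta_0)=1$ when

* $A\subseteq E$, $S\subseteq\mathcal P$, and $A\cup S$ is independent;
* $\beta_0\in\{0,1,2\}$ and $\alpha_0=2-|A|-|S|-\beta_0$.

Let $f=0$ elsewhere. It is an M-weight by (M3), translation and splitting.

For the dual side, let $W=\{\xi\in\mathbb F_q^E:\sum\xi_ev_e\in L\}$. For each $p\in\mathcal P$, choose a linear functional $\lambda_p$ on $W$ that vanishes exactly when $\sum\xi_ev_e\in p$. Define $g(-1_A,-\alpha_0;\,\gamma)=1$ when

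* $\gamma\in\{0,1,2\}^{\mathcal P}$ and $\alpha_0=|\gamma|-|A|$;
* the functionals $\xi_e$ for $e\notin A$ and $\lambda_p$ for $\gamma_p>0$ together span $W^*$.

Let $g=0$ elsewhere. To see that $g$ is an M-weight, take the matroid of the functionals $\xi_e$ together with two copies of each $\lambda_p$. Its spanning sets are the complements of the independent sets of its dual. Apply (M3) to that dual, reflect, translate, and aggregate the two copies of each $\lambda_p$.

Put $L_\gamma=L\cap\bigcap_{\gamma_p>0}p$. The spanning condition says that no nonzero $\xi$ supported on $A$ has $\sum\xi_ev_e\in L_\gamma$. Equivalently, $A$ is independent and $L_A\cap L_\gamma=0$.

**Step 2: the quadratic form.** Multiply $f$ by $w^A$ and apply Lemma 2.1, pairing the coordinates in $E$ and the coordinate $\alpha_0$. Nonzero terms have $|S|+\beta_0+|\gamma|=2$. Sorting the sets $A$ by $L_A$ shows that $R$ is the degree-two part of
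$$e^{x_0}\Big[U\big(1+|x|+\tfrac12G(x)\big)e^{|y|}+\sum_pm_p\big(1+\ell_p(x)\big)\big(e^{|y|}-e^{y_p}\big)+\tfrac12\,O\,G(y)\Big].$$
Here $x_0$ is the variable for $\beta_0$, and $x,y\in\mathbb R^{\mathcal P}$. Substitute $x_0=-|y|$ and multiply by 2. It follows that
$$U\,G(x)+\sum_pm_p\big(2\ell_p(x)\ell_p(y)-\ell_p(y)^2\big)+O\,G(y)\tag{4}$$
has at most one positive eigenvalue.

Take any $z$ with $G(z)>0$, and put
$$\lambda=\frac{\sum_pm_p\,\ell_p(z)^2}{G(z)}.$$
For $x=Xz$ and $y=Yz$, the form (4) equals $G(z)\big(UX^2+2\lambda XY+(O-\lambda)Y^2\big)$. It is not positive definite and $U>0$, so
$$OU\le\lambda^2+\lambda U.\tag{5}$$

**Step 3: the test vector.** Fix $c,s>0$ with $c^2+s^2=1$. Put $b_{\langle v_j\rangle}=c$, $b_{\langle v_i\rangle}=s$, and $b_p=1$ for the other $q-1$ points. Let
$$\theta=\frac{c+s+q-1}{q},\qquad z_p=\theta-b_p.$$
Then $|z|=\theta$ and $\ell_p(z)=b_p$. Therefore $\sum_pm_p\ell_p(z)^2=c^2H_i+s^2H_j$, and
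$$G(z)=q(\theta^2-1)=2cs\cdot\frac{c+s+2q-1}{q(c+s+1)}\ge\frac{2cs}{\rho_q}.$$
The last inequality holds because the fraction decreases in $c+s$, and $c+s\le\sqrt2$.

Thus $\lambda\le\rho_q(c^2H_i+s^2H_j)/(2cs)$. The infimum of the right side over $c,s$ is $\rho_qH$. Now apply (5). ∎

**Proof of the upper bound in Theorem C.** Let $r$ be the rank of $M$, and let $F_{ab}$ be the basis sums used in the proof of Theorem B. Replace $w$ by $Kw$ and let $K\to\infty$. Then
$$\frac{O}{K^r}\to F_{00},\qquad\frac{H_i}{K^{r-1}}\to F_{10},\qquad\frac{H_j}{K^{r-1}}\to F_{01},\qquad\frac{U}{K^{r-2}}\to F_{11}.$$
Dividing Proposition 5.1 by $K^{2r-2}$ gives $F_{00}F_{11}\le\rho_q^2F_{10}F_{01}$. ∎

**Proof of Theorem D(2).** For independent sets the odds ratio is
$$\frac{U\,(U+\sum_pm_p+O)}{(U+H_i)(U+H_j)}.$$
We have $\sum_pm_p\le H_i+H_j$. So the numerator exceeds the denominator by at most
$$OU-H^2\le(\rho^2-1)H^2+\rho HU,\qquad\text{where }\rho=\rho_2=\frac{2+4\sqrt2}{7}.$$
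The denominator is at least $(U+H)^2$. It therefore suffices to show that
$$(U+H)^2-3\big((\rho^2-1)H^2+\rho HU\big)=U^2+(2-3\rho)HU+(4-3\rho^2)H^2$$
is nonnegative. Its discriminant is $3(7\rho^2-4\rho-4)=0$, so it is a square. ∎

## 6. Lower bounds

Let $V=V_1+V_2$ be a vector space over $\mathbb F$, where $\dim V_1=\dim V_2=n+1$ and $V_1\cap V_2=\langle d_0\rangle$ is one-dimensional. Thus $\dim V=2n+1$. For $k=1,2$, choose $d_k\in V_k\setminus\langle d_0\rangle$ and put $\Pi_k=\langle d_0,d_k\rangle$.

The matroid consists of finite families $E_1$ in $V_1$ and $E_2$ in $V_2$, regarded as disjoint, together with
$$v_i=d_0,\qquad v_j=d_1+d_2 .$$
All weights are 1.

Let $T_+$, $T_0$ and $T_-$ be the numbers of subsets of $E_k$ that form a basis of $V_k$, of $V_k/\langle d_0\rangle$ and of $V_k/\Pi_k$, respectively. In our examples these numbers do not depend on $k$. Let $D$ be the number of pairs of $n$-subsets $A_1\subseteq E_1$, $A_2\subseteq E_2$ for which $A_1\cup A_2\cup\{j\}$ is a basis.

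We count bases by the numbers of their elements in $E_1$ and $E_2$. Up to exchanging the two sides, the possibilities are as follows.

| Elements of $\{i,j\}$ in the basis | Possible sizes | Number of bases |
|---|---|---|
| neither | $(n+1,n)$ | $F_{00}=2T_+T_0$ |
| $i$ only | $(n,n)$ | $F_{10}=T_0^2$ |
| $j$ only | $(n+1,n-1)$ or $(n,n)$ | $F_{01}=2T_+T_-+D$ |
| both | $(n,n-1)$ | $F_{11}=2T_0T_-$ |

In every case except the one counted by $D$, the elements on the first side, with $i$ if it is present, form a basis of $V_1$. The count then follows by passing to $V/V_1\cong V_2/\langle d_0\rangle$, where $v_j$ becomes $d_2$. Hence the odds ratio is
$$\frac{4T_+T_-}{2T_+T_-+D}.\tag{6}$$

To compute $D$, let $A_k$ be an independent $n$-subset spanning the hyperplane $\ker\varphi_k$ of $V_k$. A functional on $V$ that vanishes on $A_1\cup A_2$ is a pair $(a_1\varphi_1,a_2\varphi_2)$ with $a_1\varphi_1(d_0)=a_2\varphi_2(d_0)$. It vanishes on $v_j$ when $a_1\varphi_1(d_1)+a_2\varphi_2(d_2)=0$. So the pair $(A_1,A_2)$ is counted by $D$ exactly when
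$$\varphi_1(d_0)\varphi_2(d_2)+\varphi_1(d_1)\varphi_2(d_0)\ne0.\tag{7}$$

**Infinite fields.** Let each $E_k$ consist of $2n$ vectors. Each basis condition above is the nonvanishing of a determinant that is not identically zero as a polynomial in these vectors. Since $\mathbb F$ is infinite, we can satisfy all of these finitely many conditions at once. Then
$$T_0=\binom{2n}{n},\qquad T_+=T_-=\frac{n}{n+1}\,T_0,\qquad D=T_0^2,$$
and (6) equals
$$\frac{4n^2}{3n^2+2n+1}.$$
This tends to $4/3$ as $n\to\infty$. For $n=5$ it is $50/43>8/7$, and the matroid has rank 11 and 22 elements. This completes the proof of Theorem A(3).

The table also shows that every independent $2n$-set avoiding $j$ becomes a basis when $j$ is added. Since $F_{00}>0$, the element $j$ is not a coloop, and so it is free. The constant in Theorem B is therefore best possible.

**The field $\mathbb F_q$.** Let $E_k$ consist of all $Q=q^{n+1}$ vectors of $V_k$. Then
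$$T_0=\frac1{n!}\prod_{l=1}^n(Q-q^l),\qquad T_+=\frac{Q-1}{n+1}\,T_0,\qquad T_-=\frac{n}{Q-q}\,T_0 .$$

Consider the independent $n$-subsets of $E_k$ whose span meets $\Pi_k$ in a given one-dimensional subspace. Their number is the same for all $q+1$ such subspaces, because the stabilizer of $\Pi_k$ in $\mathrm{GL}(V_k)$ permutes these subspaces transitively. The $q$ subspaces other than $\langle d_0\rangle$ together account for $T_0$ subsets. So the common number is $T_0/q$.

Condition (7) requires both restrictions $\varphi_k|_{\Pi_k}$ to be nonzero. For each of the $q+1$ possible kernels on the first side, it excludes exactly one kernel on the second side. Therefore
$$D=(q+1)\,q\,(T_0/q)^2=(1+1/q)\,T_0^2 .$$
As $n\to\infty$ we have $T_+T_-/T_0^2\to1$, so (6) tends to $4/(3+1/q)$. This is the lower bound in Theorem C.

The numerical assertions in Theorem C follow from $\rho_2^2=1.1964\ldots$ and $\rho_3^2=1.2749\ldots$. ∎

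## 7. What remains open

These results do not determine $\alpha_{\rm Mat}$. They narrow its range from $[8/7,\,2]$ to $[4/3,\,\kappa]$. Theorem B suggests asking whether $\alpha_{\rm Mat}=4/3$. One may also ask whether $\alpha_{\mathbb F_q}=4q/(3q+1)$. For $q=2$ this is the conjecture $\alpha_{\mathbb F_2}=8/7$ of [HSW], which our examples do not contradict.
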